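# Reflection positivity forces the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic gradient field on $\mathbb Z^d$, $d\ge2$, that has square-integrable increments and is reflection positive in the coordinate and diagonal hyperplanes scales to a multiple of the Gaussian free field (GFF). The proof uses no small parameter, ellipticity or integrability. We deduce the full-plane GFF limit of the solid-on-solid model throughout its rough phase, including the transition. We also obtain scaling limits for all even convex nearest-neighbour potentials. In $d\ge3$ we prove that the transverse spins of the XY and Heisenberg models scale to independent GFFs at every temperature with spontaneous magnetisation.

## 1. Introduction

### 1.1 The problem and previous results

Bauerschmidt, Park and Rodriguez [BPR] proved that the planar Discrete Gaussian model scales to the GFF at high temperature. The underlying conjecture is one of universality. A height model should scale to the GFF throughout its rough phase, whatever its potential. The Goldstone modes of a spin system should do the same throughout its ordered phase. To our knowledge, the best previous results are the following.

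* **Integer heights.** The Discrete Gaussian model was recently settled throughout its rough phase, with the critical value $8\pi$ [O1]. GFF limits are also known for the six-vertex model [DKLM, O2], for Lipschitz heights on the triangular lattice [O3], and for tilted interfaces at low temperature [LL]. For the solid-on-solid (SOS) model at zero slope, logarithmic delocalisation was known [FS, La], but no GFF limit at any temperature.
* **Real heights.** The GFF limit is known for uniformly convex potentials [NS], and for several further classes [AT, AW, BCS].
* **Continuous spins in $d\ge3$.** Infrared bounds hold at all temperatures [FSS]. Exact spin-wave asymptotics were known only at sufficiently low temperature, for $N$-vector models [BO] and the Villain model [DW].
* **Critical Ising model in $d\ge5$.** Scaling limits are Gaussian [Ai, Fr], and the two-point function has order $|x|^{2-d}$ [DP]. Its exact asymptotics for nearest-neighbour interactions required large $d$ [Sa].

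We prove one theorem that applies in all four settings.

### 1.2 The general theorem

A *gradient field* is a random map $\varphi:\mathbb Z^d\to\mathbb R^N$, defined up to an additive constant, with translation-invariant law and square-integrable increments. For finitely supported $f:\mathbb Z^d\to\mathbb R^N$ with zero sum, put $\varphi(f)=\sum_x f(x)\cdot\varphi_x$ and $\hat f(p)=\sum_xf(x)e^{ip\cdot x}$. Integrals over powers of $\mathbb T=\mathbb R/2\pi\mathbb Z$ use normalised Haar measure.

The *roots* are the vectors $\pm e_i$ and $\pm e_i\pm e_j$, $i\neq j$. For a root $v$, let $\theta_v$ be the reflection in $v^\perp$. The field is *reflection positive for $v$* if its law is $\theta_v$-invariant and
$$\mathbb E[\,\overline{\theta_vF}\,F\,]\ge0$$
for every bounded function $F$ of the field in $\{x\cdot v\ge0\}$. It is *fully reflection positive* (FRP) if this holds for all roots. We use the same terms for ordinary stationary fields.

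**Theorem A.** *Let $d\ge2$ and let $\varphi$ be an FRP gradient field. There is a positive semidefinite $N\times N$ matrix $\Sigma$ with the following properties.*

*(a) In a punctured neighbourhood of $0$, the spectral measure of $\varphi$ has a continuous density $H$, and $|p|^2H(p)\to\Sigma$ as $p\to0$.*

*(b) Suppose that $\varphi$ is ergodic. Let $f_n$ be finitely supported with zero sum. Suppose that $\hat f_n\to0$ locally uniformly on $\mathbb T^d\setminus\{0\}$, and that*
$$\sup_n\int\frac{|\hat f_n|^2}{|p|^2}\,dp<\infty,\qquad \int\frac{\overline{\hat f_n}\cdot\Sigma\hat f_n}{|p|^2}\,dp\to\gamma .$$
*Then $\varphi(f_n)$ converges in law to $\mathcal N(0,\gamma)$, and its variance converges to $\gamma$.*

*If $d\ge3$ and $\varphi$ is an ordinary centred, square-integrable, ergodic field, the zero-sum condition can be dropped.*

For $N=1$ write $\Sigma=\sigma^2$. Given $f\in C_c^\infty(\mathbb R^d)$ with zero integral, set
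$$f_L(x)=L^{d/2-1}\int_{(x+[0,1)^d)/L}f .$$
By Poisson summation, (b) applies and gives
$$\varphi(f_L)\Rightarrow\mathcal N\big(0,\sigma^2(f,(-\Delta)^{-1}f)\big)\qquad(L\to\infty).$$
By linearity the convergence is joint in $f$. We then say that $\varphi$ *scales to $\sigma\cdot$GFF*. In $d=2$, (b) also gives
$$\frac{\varphi_x-\varphi_0}{\sqrt{\log|x|}}\Rightarrow\mathcal N(0,\sigma^2/\pi),\qquad \frac{\operatorname{Var}(\varphi_x-\varphi_0)}{\log|x|}\to\frac{\sigma^2}\pi. \tag{1}$$

### 1.3 Applications

Let either $E=\mathbb Z$ and $d=2$, or $E=\mathbb R$ and $d\ge2$. Let $V:E\to\mathbb R\cup\{+\infty\}$ be even and convex, finite at some nonzero point, with $V(s)\to\infty$ as $|s|\to\infty$. By Sheffield [Sh], the Hamiltonian $\sum_{x\sim y}V(\varphi_x-\varphi_y)$ has a unique ergodic gradient Gibbs measure $\mathbb P_V$ with slope zero and finite specific free energy.

A finite $V$ on $\mathbb Z$ is *super-Gaussian* if $V(s+1)-2V(s)+V(s-1)$ is nonincreasing for $s\ge0$. This includes $\beta|s|^\alpha$ for $1\le\alpha\le2$. The model is *delocalised* if the variance at the centre of a box with zero boundary values diverges with the size of the box.

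**Theorem B (height functions).**

1. *$\mathbb P_V$ is FRP. Hence it scales to $\sigma_V\cdot$GFF for some $\sigma_V\in[0,\infty)$.*
2. *If $E=\mathbb Z$ and $V$ is super-Gaussian, then $\sigma_V>0$ if and only if the model is delocalised.*
3. *If $E=\mathbb R$, $V\in C^2$ and $V''$ grows at most polynomially, then $\sigma_V^2\ge1/\mathbb E\,V''(\varphi_{e_1}-\varphi_0)>0$.*

For the SOS model $V=\beta|\cdot|$, the delocalised values of $\beta$ include all small $\beta$ [FS, LO] and form a closed set [La]. So part 2 covers the roughening transition itself.

Next consider spins $S_x\in\mathbb S^{N-1}$ with weight $\exp(\beta\sum_{x\sim y}S_x\cdot S_y+h\sum_xS^1_x)$. Let $\mathbb P_h$ be the infinite-volume state for $h>0$, and let $\mathbb P^+$ be any limit point as $h\downarrow0$. Put $m=\mathbb E^+S_0^1$. Let $G(x)=c_d|x|^{2-d}$ be the Green function of $-\Delta$ on $\mathbb R^d$.

**Theorem C (spin waves).** *Let $d\ge3$ and $N\in\{2,3\}$, and let $\beta$ be any inverse temperature with $m>0$. There is $A\in[m^2/\beta,1/\beta]$ such that, under $\mathbb P^+$, the fields $S^2,\dots,S^N$ scale jointly to independent copies of $\sqrt A\cdot$GFF. Moreover $\mathbb E^+[S_0^aS_x^a]\sim A\,G(x)$ for $a\ge2$.*

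**Theorem D (Ising).** *For every $d\ge5$, the critical nearest-neighbour Ising model scales to $\sigma\cdot$GFF with $\sigma>0$, and its two-point function is asymptotic to $\sigma^2G(x)$.*

These results concern infinite volume and zero slope. They give no rate and no formula for $\sigma$. In particular, we do not prove the universal critical value for the SOS model.

### 1.4 Method and credit

Part (a) follows from a concavity property of $1/H$ in every root direction. The underlying spectral representation is classical, and the monotonicity it yields is used in [ADC]. Several mirrors are used to force isotropy of covariances in [O3] on the triangular lattice and in [Q] on $\mathbb Z^3$. We claim no priority for that idea.

The main new result is part (b), a lattice counterpart of Pohlmeyer's theorem that a field with a free two-point function is free [Po]. It needs only second moments. We expose the field one slice at a time and show that the resulting partial characteristic functions have bounded total energy for the transfer operator. This replaces the martingale approximation of Kipnis and Varadhan [KV]. We then argue by induction on the dimension, in the spirit of Volný [Vo].

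## 2. Preliminaries

The first lemma applies to both gradient fields and ordinary fields.

**Lemma 1.**

1. *Suppose the field is reflection positive for $v$. If a random variable $Z$ is invariant under translation by some $z$ with $z\cdot v\ne0$, then $\theta_vZ=Z$ almost surely.*
2. *An ergodic FRP field is ergodic under each single translation $e_i$.*
3. *Almost every ergodic component of an FRP field is FRP.*

*Proof.* We may take $Z$ real and bounded. Approximate it in $L^2$ by local functions and translate these by multiples of $z$. This shows that $Z$ is measurable with respect to each of the two half-spaces. Hence $F=Z-\theta_vZ$ is measurable with respect to $\{x\cdot v\ge0\}$, and $0\le\mathbb E[F\,\theta_vF]=-\mathbb EF^2$. This proves 1.

For 2, let $Z$ be $e_i$-invariant. Then $Z=\theta_{e_i-e_j}Z$, so $Z$ is $e_j$-invariant for every $j$.

For 3, let $I$ be the indicator of an invariant event. It is fixed by $\theta_v$ and measurable with respect to each half-space. So conditioning on $I=1$ preserves reflection invariance, and $\mathbb E[I\,\overline{\theta_vF}F]=\mathbb E[\overline{\theta_v(IF)}\,IF]\ge0$. Apply this to a countable determining family of local functions. ∎

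By part 1, the empirical slope of a gradient field is fixed by $\theta_v$. It therefore vanishes whenever reflection positivity holds for a spanning set of roots.

Let $\varphi$ be a scalar FRP gradient field. Its increments are centred, and their matrix spectral measure has no atom at $0$. Since $\nabla_i\nabla_j\varphi=\nabla_j\nabla_i\varphi$, that measure has the form $(e^{-ip_i}-1)(e^{ip_j}-1)\,\mu(dp)$. Here $\mu$ is a measure on $\mathbb T^d\setminus\{0\}$ with $\int|p|^2d\mu<\infty$, which we call the spectral measure of $\varphi$. It satisfies
$$\mathbb E|\varphi(f)|^2=\int|\hat f|^2\,d\mu .$$

We use two density facts.

* Transforms of zero-sum functions are dense in $L^2(\mu)$. So $\varphi(f)$ is defined for all $\hat f\in L^2(\mu)$.
* Suppose $F\in L^2(\mu)$ is constant in the direction of a root $v$ and vanishes on the circle $\mathbb Tv$. Then $F$ is a limit of transforms of zero-sum functions supported in $\mathbb Z^d\cap v^\perp$.

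To prove these, take a nonnegative trigonometric polynomial $\omega$ on $\mathbb T^d$, respectively on $\mathbb T^d/\mathbb Tv$, that vanishes only at $0$. The measure $\omega^2\mu$ is finite, so $F/\omega$ can be approximated by trigonometric polynomials in $L^2(\omega^2\mu)$.

An ordinary centred ergodic field has no spectral atom at $0$. For such a field the extension agrees with $\sum f(x)\varphi_x$, also when $\sum f\ne0$.

For vector fields, invariance under $x\mapsto-x$ makes the matrix spectral measure real and symmetric. It is therefore determined by the scalar fields $a\cdot\varphi$, and it suffices to prove Theorem A(a) for $N=1$.

## 3. The covariance

In this section $\varphi$ is scalar and FRP. Put $\boldsymbol\pi=(\pi,\dots,\pi)$, $\Omega=\mathbb T^d\setminus\{0,\boldsymbol\pi\}$ and $\varrho(p)=\operatorname{dist}(p,\{0,\boldsymbol\pi\})$.

A *$v$-line* is a circle $k\mapsto q+kv$, $k\in\mathbb T$, with $q\in v^\perp\subset\mathbb R^d$. The function $s_v(p)=|\sin(p\cdot v/|v|^2)|$ is well defined on $\mathbb T^d$ and equals $|\sin k|$ on such a line.

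**Lemma 2.** *Let $p\in\Omega$. The roots $v$ such that $s_v(p)>0$ and the $v$-line through $p$ misses $0$ span $\mathbb R^d$. So do the roots with $s_v(p)\ge c\varrho(p)$, for some $c=c(d)>0$.*

*Proof.* Fix $j$. If some $p_i$ differs from both $p_j$ and $-p_j$ in $\mathbb T$, then both $e_i+e_j$ and $e_i-e_j$ belong to the first family. Otherwise all coordinates equal $\pm p_j$. Then $p_j\notin\{0,\pi\}$, and $e_j$ belongs to that family. In either case $e_j$ is in the span.

For the second claim near $0$, let $|p_i|$ be maximal. Use $e_i$ and, for each $j\ne i$, the root $v=e_i\pm e_j$ with $|p\cdot v|=|p_i|+|p_j|$. Near $\boldsymbol\pi$ use $s_v(p+\boldsymbol\pi)=s_v(p)$. Elsewhere use the first claim and compactness. ∎

For $|\lambda|<1$ and $s=2-2\cos k$, write the Poisson kernel as
$$K_\lambda(k)=\frac{1-\lambda^2}{D_s(\lambda)},\qquad D_s(\lambda)=(1-\lambda)^2+\lambda s=|1-\lambda e^{ik}|^2 .$$
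Since $|1-\lambda e^{\pm ik}|\ge|\sin k|$, we have, uniformly in $\lambda$,
$$|\partial_k^nK_\lambda|\le C_n|\sin k|^{-n}K_\lambda. \tag{2}$$

**Lemma 3.** *On $\Omega$, the measure $\mu$ has a locally Lipschitz density $H$, which is either identically zero or everywhere positive. For each $v$-line contained in $\Omega$ there is a finite positive measure $\nu$ on $(-1,1)$ with*
$$H(q+kv)=\int K_\lambda(k)\,\nu(d\lambda). \tag{3}$$
*Moreover, almost everywhere and with constants depending only on $d$ and $n$,*
$$|\partial_v^nH|\le C_ns_v^{-n}H,\qquad|\nabla H|\le CH/\varrho. \tag{4}$$

*Proof.* Take a $v$-line that misses $0$. A thin tube around it has coordinates $(q,k)\in U\times\mathbb T$, with $U\subset v^\perp$ open. Let $w\in C_c(U)$ be real, and choose $x_0\in\mathbb Z^d$ with $x_0\cdot v=1$. For $p=q+kv$,
$$w(q)e^{ink}=\big(w(q)e^{-inq\cdot x_0}\big)\,e^{ip\cdot nx_0}.$$
By the second density fact, this is a limit of transforms of zero-sum functions supported in $\{x\cdot v=n\}$.

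The reflection $\theta_v$ acts by $k\mapsto-k$. So reflection positivity shows that $c_n=\int w^2e^{ink}\,d\mu$ is even in $n$ and that $(c_{n+n'})_{n,n'\ge0}$ is positive semidefinite. The sequence is bounded, so Hamburger's theorem gives $c_n=\int_{[-1,1]}\lambda^{|n|}\,\nu_w(d\lambda)$ with $\nu_w\geq0$. Thus the $k$-marginal of $w^2\mu$ is a mixture of the kernels $K_\lambda$ and of atoms at $k=0,\pi$.

Fix a point of the tube with $\sin k\ne0$. By (2), for small $t$,
$$\int\psi(p-tv)\,d\mu\le e^{C|t|}\int\psi\,d\mu$$
whenever $\psi=w(q)^2\chi(k)\ge0$ is supported near that point. By approximation, this holds for all continuous $\psi\ge0$ supported near it.

Now apply this along the first spanning family of Lemma 2. Near each point of $\Omega$ we obtain the same inequality for all small translations $z\in\mathbb R^d$. Mollifications of $\mu$ therefore satisfy $H_\varepsilon(p+z)\le e^{C|z|}H_\varepsilon(p)$ there. They are locally bounded in $L^1$, hence uniformly Lipschitz. So $\mu$ has a density $H$ satisfying the same inequality. Its zero set is open and closed in the connected set $\Omega$.

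On a line contained in $\Omega$, let $w^2$ tend to a point mass. This gives (3), with no atoms at $\lambda=\pm1$ because $H$ is continuous. The identity extends to $k=0,\pi$ by monotone and dominated convergence. Finally, (4) follows from (2), (3) and Lemma 2. ∎

**Proposition 4.** *We have $H\le C\varrho^{-2}$. As $k\downarrow0$, the quantity $(2-2\cos k)H(ke_1)$ decreases to a limit $\sigma^2$. Moreover $|p|^2H(p)\to\sigma^2$ as $p\to0$.*

*Proof.* Assume $H>0$. By (3) and the Cauchy–Schwarz inequality,
$$\frac1{H(q+kv)}=\min\Big\{\int\frac{D_s(\lambda)}{1-\lambda^2}\,\psi(\lambda)^2\,d\nu:\ \int\psi\,d\nu=1\Big\}.$$
This is an infimum of affine functions of $s$. Hence $1/H(q+kv)$ is concave in $s\in(0,4)$. By continuity this holds on every $v$-line.

Positivity and concavity imply that $sH$ is nondecreasing in $s$ and that $(4-s)H$ is nonincreasing. By (4), the values of $H$ on a small sphere around $0$ or $\boldsymbol\pi$ are uniformly comparable. This proves the first two claims, and also the third if $\sigma=0$.

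Suppose $\sigma>0$. By (4), the functions $F_\varepsilon(p)=1/(\varepsilon^2H(\varepsilon p))$ are precompact in $C(\mathbb R^d\setminus\{0\})$ as $\varepsilon\to0$. Let $F$ be a limit point. Monotonicity along the lines through $0$ gives $F(kv)=a_v|kv|^2$. By symmetry, $a_v=a:=\sigma^{-2}$ for all coordinate roots, and $a_v$ has a common value $b$ for all diagonal roots.

For $0\ne q\perp v$, the function $F(q+kv)$ is concave in $|kv|^2$. Since $|\nabla\log F|\le C/|p|$, we have $F(q+kv)/F(kv)\to1$ as $k\to\infty$. So its slope at infinity is $a_v$, and its slope everywhere is at least $a_v$. That is,
$$F(q+kv)-a_v|kv|^2\quad\text{is nondecreasing in }|k|. \tag{5}$$

Compare $k=0$ and $k=1$ in (5). The choice $q=e_1$, $v=e_2$ gives $2b-a\ge a$. The choice $q=e_1+e_2$, $v=e_1-e_2$ gives $4a-2b\ge2b$. Hence $a=b$.

Thus $R=F-a|p|^2$ vanishes on the axes and does not decrease as one moves perpendicularly away from any mirror. By symmetry, assume $p_1\ge p_j\ge0$ for all $j$. Replacing $p_j$ by $0$ moves towards a coordinate mirror. Replacing $(p_1,p_j)$ by $(p_1+p_j,0)$ moves away from a diagonal mirror. Doing each for $j=2,\dots,d$ gives
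$$0=R(p_1e_1)\le R(p)\le R\big((p_1+\dots+p_d)e_1\big)=0 .$$
So every limit point equals $a|p|^2$. ∎

This proves Theorem A(a). For the spin models we also need a version in position space.

**Proposition 5.** *If $d\ge3$ and $\mu$ has a bounded density near $\boldsymbol\pi$, then $\int e^{ip\cdot x}d\mu=(\sigma^2+o(1))\,G(x)$ as $|x|\to\infty$.*

*Proof.* Let $\chi$ be a smooth radial cutoff equal to $1$ near $0$, and fix $M$ large.

By Proposition 4 and dominated convergence, the contribution of $\chi(|x|p/M)H$, multiplied by $|x|^{d-2}$, tends to
$$\frac{\sigma^2}{(2\pi)^d}\int_{\mathbb R^d}e^{iz_1}\chi(z/M)|z|^{-2}\,dz.$$
This tends to $\sigma^2G(e_1)$ as $M\to\infty$. The contribution of $\chi(|x|(p-\boldsymbol\pi)/M)H$ is $O(M^d|x|^{-d})$.

Split the remainder by a smooth Whitney partition of unity. There are $O(1)$ pieces at each dyadic distance $\varrho\ge cM/|x|$. Each is supported in a ball of radius $c\varrho$, on which a fixed spanning set of roots satisfies $s_v\ge c\varrho$. One of these roots has $|v\cdot x|\ge c|x|$. Integrating by parts $d$ times along it and using (4) bounds the piece by $C\varrho^{d-2}(\varrho|x|)^{-d}$. The sum of these bounds is $O(M^{-2}|x|^{2-d})$. ∎

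## 4. The central limit theorem

A sequence $g_n$ in $\ell^2$ is *flat* if it is bounded and $\|\nabla g_n\|\to0$. The mass of $|\hat g_n|^2$ outside any neighbourhood of $0$ then tends to zero. A sequence $X_n$ of centred variables with bounded variance is *asymptotically Gaussian* if $\mathbb Ee^{isX_n}-e^{-s^2\mathbb EX_n^2/2}\to0$ for all $s\in\mathbb R$.

### 4.1 An energy inequality

Consider a stationary field or gradient field on $\mathbb Z\times\mathbb Z^{D-1}$, $D\ge1$, that is reflection positive for $e_1$. Write sites as $(t,y)$ and frequencies as $(k,q)$. Let $\tau$ shift observables by one unit in $t$, and put $\theta=\theta_{e_1}$. *Future* and *past* variables are those measurable with respect to $\{t\ge0\}$ and $\{t\le0\}$.

We recall the Osterwalder–Schrader construction (see [FILS]). The form $\langle[F],[F']\rangle=\mathbb E[\overline{\theta F}F']$ on square-integrable future variables defines a Hilbert space, with $\|[F]\|\le\|F\|_2$. The map $T[F]=[\tau F]$ is a self-adjoint contraction. If $B$ is real and measurable with respect to the slice $t=0$, then $\theta B=B$, so multiplication by $e^{iB}$ is an isometry.

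For a past variable $W$, put $W^\sharp=[\theta\overline W]$. Then $\mathbb E[WF]=\langle W^\sharp,[F]\rangle$. Define
$$\mathcal E(w)=\|w\|^2-\|Tw\|^2,\qquad\|z\|_*^2=\sum_{n\ge0}\|T^nz\|^2\in[0,\infty].$$
These are the quadratic forms of $1-T^2$ and its inverse. By the spectral theorem, if $\|z\|_*<\infty$,
$$|\langle w,z\rangle|\le\mathcal E(w)^{1/2}\|z\|_*. \tag{6}$$

**Lemma 6.**

1. *Let $A_t$ be real and measurable with respect to slice $t$, with only finitely many nonzero. Put $U_t=\exp(i\sum_{s\le t}A_s)$. Then $\sum_t\mathcal E((\tau^{-t}U_t)^\sharp)\le1$.*
2. *Let $W$ be a past variable with $|W|\le1$. Let $B$ be real and measurable with respect to slice $0$. Then*
$$\mathcal E((e^{iB}W)^\sharp)\le2\mathcal E(W^\sharp)+\mathbb E(\tau^2B-B)^2 .$$

*Proof.* The vectors $z_t=(\tau^{-t}U_t)^\sharp$ satisfy $z_t=e^{-i\tau^{-t}A_t}Tz_{t-1}$. Hence $\mathcal E(z_t)=\|z_t\|^2-\|z_{t+1}\|^2$. The sum telescopes, and $\|z_t\|\le1$. This proves 1.

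For 2, put $\psi(s)=\mathcal E((e^{isB}W)^\sharp)\ge0$. Then
$$\psi(s)=\|W^\sharp\|^2-\mathbb E\big[W\,(\tau^2\theta\overline W)\,e^{is(B-\tau^2B)}\big].$$
Therefore $\psi(1)+\psi(-1)-2\psi(0)\le\mathbb E[2-2\cos(B-\tau^2B)]\le\mathbb E(B-\tau^2B)^2$. Now drop $\psi(-1)\ge0$. ∎

### 4.2 Adding one dimension

Let $\mathcal U$ be a subspace of $\ell^2(\mathbb Z^{D-1};\mathbb R^N)$, and let $P:\mathcal U\to\mathcal U$ be a linear contraction. Suppose that $\varphi_0(u)$ is a real, centred, square-integrable variable, linear in $u\in\mathcal U$ and measurable with respect to slice $0$. Put
$$\varphi_t(u)=\tau^t\varphi_0(u),\qquad\xi_t(u)=\varphi_t(u)-\varphi_{t-1}(Pu).$$
If $g$ has finitely many nonzero slices $g_t$, all in $\mathcal U$, put $\xi(g)=\sum_t\xi_t(g_t)$. We assume the following. When $D=1$ the variable $q$ is absent.

**(H1)** We have $\mathbb E\,\xi(g)^2=\int\overline{\hat g}\cdot h\hat g\,dp$, where the matrix function $h$ is bounded and is continuous near $\mathbb T\times\{0\}$. Also $\mathbb E(\varphi_2(u)-\varphi_0(u))^2\le C\|u\|^2$.

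**(H2)** For $j\ge1$, $\|[\xi_j(u)]\|_*^2\le\int\Gamma_j(q)|\hat u(q)|^2dq$. Here $0\le\Gamma_j\le C$, and $\bar\Gamma_j:=\limsup_{q\to0}\Gamma_j(q)$ tends to $0$ as $j\to\infty$.

**(H3)** If $D=1$, the shift $\tau$ is ergodic. If $D\ge2$, then for every even $\ell$ and every flat sequence of unit vectors $u_n\in\mathcal U$, each linear combination of
$$Y_n=\ell^{-1/2}\sum_{j=1}^\ell\xi_j(u_n)\qquad\text{and}\qquad\theta Y_n$$
is asymptotically Gaussian.

**Proposition 7.** *Under (H1)–(H3), $\xi(g_n)$ is asymptotically Gaussian for every flat sequence $g_n$.*

By (H1), the conclusion extends to $g_n$ in the $\ell^2$ closure of the allowed class.

Write $Q(g)=\sum_xg(x)\cdot h(0)g(x)$, and use the same notation for a single slice. Put $\eta_\ell=\ell^{-1}\sum_{j=1}^\ell\bar\Gamma_j$, which tends to $0$. We first show that the square of a block sum is nearly uncorrelated with the past.

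**Lemma 8.** *There are $\varepsilon_\ell\to0$ with the following property. Let $\ell$ be even, let $u_n\in\mathcal U$ be a flat sequence of unit vectors, and define $Y_n$ as in (H3). Let $W_n$ be past variables with $|W_n|\le1$ and $\mathcal E(W_n^\sharp)\to0$. Then $(Y_n^2)$ is uniformly integrable, and*
$$\limsup_n\big|\mathbb E[W_n(Y_n^2-Q(u_n))]\big|\le\varepsilon_\ell .$$

*Proof.* By (H1) and Fejér's theorem, $\limsup_n|\mathbb EY_n^2-Q(u_n)|$ is bounded by a quantity that depends only on $\ell$ and tends to $0$. So we may replace $Q(u_n)$ by $\mathbb EY_n^2$. We may also pass to subsequences.

*Case $D\ge2$.* By (H3), we may assume that $(Y_n,\theta Y_n)$ converges in law, together with its second moments, to a centred Gaussian pair $(Z,Z')$. This gives uniform integrability.

The covariance of $Z$ and $Z'$ is $\kappa=\lim\|[Y_n]\|^2$. We have $[\xi_j(u)]=T^{j-1}[\xi_1(u)]$, and for $|\lambda|<1$,
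$$\Big(\sum_{j=0}^{\ell-1}\lambda^j\Big)^2\le\frac4{1-\lambda^2}\sum_{j=0}^{\ell-1}\lambda^{2j}.$$
Hence (H2) gives $\kappa\le4\eta_\ell$. With $F_M(y)=\min(y^2,M)-\mathbb EZ^2$,
$$|\mathbb E[W_nF_M(Y_n)]|^2\le\|[F_M(Y_n)]\|^2\longrightarrow\mathbb E[F_M(Z)F_M(Z')].$$
As $M\to\infty$, the right side tends to $2\kappa^2\le32\eta_\ell^2$. Uniform integrability removes the truncation on the left.

*Case $D=1$.* We may assume that $u_n$ converges in $\mathbb R^N$, so that $Y_n\to Y$ in $L^2$. Since $\|(1-T^{2j})w\|^2\le j\,\mathcal E(w)$, we have $\mathbb E[W_n(F-\tau^{2j}F)]\to0$ for each $j\geq0$ and each bounded future variable $F$. By approximation this holds for integrable $F$. Take $F=Y^2-\mathbb EY^2$. For every $M$,
$$\limsup_n|\mathbb E[W_nF]|\le\Big\|\frac1M\sum_{j=0}^{M-1}\tau^{2j}F\Big\|_1\le\Big\|\frac1{2M}\sum_{j=0}^{2M-1}\tau^jF\Big\|_1+\frac12\|F-\tau F\|_1 .$$
The first term on the right tends to $0$ as $M\to\infty$, by ergodicity. The second is at most $\|Y\|_2\|Y-\tau Y\|_2\le C\ell^{-1/2}$. ∎

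*Proof of Proposition 7.* By (H1), $\mathbb E\,\xi(g_n)^2=Q(g_n)+o(1)$. Multiples of flat sequences are flat, so it suffices to prove
$$\mathbb Ee^{i\xi(g_n)}-e^{-Q(g_n)/2}\to0 .$$
We suppress $n$ and fix an even $\ell$. Flatness gives $\sum_t\big|\|g_{t+1}\|^2-\|g_t\|^2\big|\to0$. Hence $\max_t\|g_t\|\to0$, and the sum of $\|g_t\|^2$ over each residue class modulo $\ell$ is $\|g\|^2/\ell+o(1)$.

*Step 1: choice of blocks.* Put $W_t=\exp(i\sum_{s\le t}\xi_s(g_s))$ and $w_t=(\tau^{-t}W_t)^\sharp$. We have
$$\sum_{s\le t}\xi_s(g_s)=\sum_{s\le t}\varphi_s(g_s-Pg_{s+1})+\varphi_t(Pg_{t+1}).$$
So Lemma 6 and (H1) give $\sum_t\mathcal E(w_t)\le2+C\|g\|^2$. Choose a residue class $\mathcal B$ modulo $\ell$, depending on $n$, with
$$\sum_{b\in\mathcal B}\mathcal E(w_b)\le C/\ell. \tag{7}$$
For $b\in\mathcal B$ define
$$X_b=\sum_{j=1}^\ell\xi_{b+j}(g_{b+j}),\qquad a_b=\sum_{j=1}^\ell\|g_{b+j}\|^2,\qquad Q_b=\sum_{j=1}^\ell Q(g_{b+j}),$$
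$$R_b=\mathbb E\big[W_b(e^{iX_b}-iX_b-e^{-Q_b/2})\big].$$
Then $\mathbb EW_{b+\ell}=e^{-Q_b/2}\,\mathbb EW_b+i\,\mathbb E[W_bX_b]+R_b$. Iterating,
$$\big|\mathbb Ee^{i\xi(g)}-e^{-Q(g)/2}\big|\le\sum_b|\mathbb E[W_bX_b]|+\sum_b|R_b|. \tag{8}$$

*Step 2: the linear terms.* By (6), (7), (H2) and the Cauchy–Schwarz inequality,
$$\sum_b|\mathbb E[W_bX_b]|\le\sum_b\mathcal E(w_b)^{1/2}\sum_{j=1}^\ell\|[\xi_j(g_{b+j})]\|_*\le C\Big(\sum_{j=1}^\ell\sum_b\int\Gamma_j|\hat g_{b+j}|^2dq\Big)^{1/2}.$$
By flatness, the limit superior of the right side is at most $C\eta_\ell^{1/2}$, with $C$ independent of $\ell$.

*Step 3: the remainders.* We always have $|R_b|\le Ca_b$. Put $\delta=\|\nabla g\|$ and $\alpha=\max_ba_b$. Both tend to $0$. Call $b$ *good* if $a_b>0$, $\mathcal E(w_b)\le\sqrt\alpha$, and
$$\sum_{j=1}^\ell\big(\|g_{b+j+1}-g_{b+j}\|^2+\|\nabla_yg_{b+j}\|^2\big)\le\delta a_b .$$
By (7) and Markov's inequality, the other blocks have total weight $\sum a_b\le C\sqrt\alpha+\delta$, which tends to $0$.

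Take any sequence of good blocks $b=b_n$, and put $u_n=g_{b+1}/\|g_{b+1}\|$. This sequence is flat, and $a_b^{-1/2}g_{b+j}=\ell^{-1/2}u_n+o(1)$ in $\ell^2$ for $1\le j\le\ell$. Therefore
$$a_b^{-1/2}\tau^{-b}X_b-Y_n\to0\ \text{ in }L^2,\qquad Q_b/a_b-Q(u_n)\to0 .$$
Use $|e^{ix}-1-ix+x^2/2|\le\min(x^2,|x|^3)$, uniform integrability, and $a_b\to0$. This gives
$$R_b/a_b=-\tfrac12\,\mathbb E\big[(\tau^{-b}W_b)(Y_n^2-Q(u_n))\big]+o(1).$$
Apply Lemma 8 to the good block that maximises $|R_b|/a_b$. It follows that $\limsup_n\sum_b|R_b|\le C\varepsilon_\ell$.

Letting $n\to\infty$ and then $\ell\to\infty$ in (8) completes the proof. ∎

### 4.3 Fields with continuous spectral density

**Proposition 9.** *Let $\zeta$ be a centred, square-integrable, stationary $\mathbb R^N$-valued field on $\mathbb Z^D$, $D\ge1$, with a continuous spectral density. Suppose it is reflection positive for each $e_i$ and ergodic under each translation $e_i$. Then $\zeta(g_n)$ is asymptotically Gaussian for every flat sequence $g_n\in\ell^2$.*

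*Proof.* We use induction on $D$. Apply Proposition 7 with $\mathcal U=\ell^2$, $P=0$ and $\varphi_t(u)=\sum_yu(y)\cdot\zeta_{(t,y)}$. Hypothesis (H1) is immediate.

By the triangle inequality it suffices to check (H2) for each scalar component. Let $H$ be its spectral density and $c_n(q)=\int e^{ink}H(k,q)\,dk$. For all complex $u$,
$$\|[\varphi_n(u)]\|^2=\int c_{2n}|\hat u|^2\,dq .$$
So the continuous functions $c_{2n}$ are nonnegative, and we may take $\Gamma_j=\sum_{n\ge j}c_{2n}$. By Fejér's theorem and nonnegativity,
$$\sum_{n\in\mathbb Z}c_{2n}(q)=\tfrac12\big(H(0,q)+H(\pi,q)\big).$$
The right side is continuous, so $\Gamma_j\to0$ uniformly by Dini's theorem.

For $D=1$, (H3) is assumed. For $D\ge2$, a linear combination of $Y_n$ and $\theta Y_n$ equals $\zeta'(u_n)$, where $\zeta'_y=\sum_{|t|\le\ell}\alpha_t\zeta_{(t,y)}$ for fixed real $\alpha_t$. The field $\zeta'$ on $\mathbb Z^{D-1}$ inherits reflection positivity and ergodicity in each direction. Its spectral density is the integral over $k$ of $|\hat\alpha(k)|^2$ times that of $\zeta$, and is therefore continuous. So (H3) follows from the induction hypothesis. ∎

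### 4.4 Proof of Theorem A(b)

The continuum GFF becomes white noise after applying $\partial_t+\sqrt{-\Delta_y}$. We apply Proposition 7, with $D=d$, to a discrete version of this operator.

Let $\mathcal U$ consist of those $u$ for which $\hat u$ vanishes outside a compact subset of $\{0<|q|\le1\}$. By Section 2, $\varphi_t(u)$ is well defined and measurable with respect to the increments within slice $t$. Let $P$ be the Fourier multiplier $r=r(q)=e^{-|q|}$.

**Verification of (H1).** On $\mathbb T\times\{|q|\le1\}$ we have $h(k,q)=|1-re^{-ik}|^2H(k,q)$. Since $|1-re^{-ik}|^2\sim|p|^2$ as $p\to0$, part (a) shows that $h$ is continuous there, with $h(0)=\Sigma$. The second bound in (H1) follows from $H\le C|p|^{-2}$ on this set.

**Verification of (H2).** Again it suffices to treat one scalar component. For $0<|q|\le1$, let $\nu_q$ be the measure in (3) for the line $\mathbb T\times\{q\}$. For $t\ge1$,
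$$\|[\xi_t(u)]\|^2=\int|\hat u(q)|^2\int\lambda^{2t-2}(\lambda-r)^2\,\nu_q(d\lambda)\,dq .$$
Put $\tilde\nu_q=(1-\lambda^2)\nu_q$. Summing over $t\geq j$, we may take
$$\Gamma_j(q)=\int\lambda^{2j-2}B\,d\tilde\nu_q,\qquad B=\Big(\frac{\lambda-r}{1-\lambda^2}\Big)^2 .$$
Write $H_q[s]=H(k,q)$ when $s=2-2\cos k$. For $q\ne0$ we have $H_q[s]=\int D_s^{-1}\,d\tilde\nu_q$.

Since $|\lambda-r|\le(1-\lambda)+(1-r)$, we have $B\le8/D_4+2(1-r)^2/D_0$. Hence
$$\Gamma_j(q)\le\int B\,d\tilde\nu_q\le8H_q[4]+2(1-r)^2H_q[0]\le C .$$
Fix $\delta\in(0,1)$. The region $|\lambda|\le1-\delta$ contributes at most $C(1-\delta)^{2j-2}$ to $\Gamma_j$. It remains to show that $\int_{|\lambda|>1-\delta}B\,d\tilde\nu_q$ vanishes when first $q\to0$ and then $\delta\to0$.

*Near $\lambda=-1$.* Put $s=4-\delta^2$. For all $\lambda\in(-1,1)$,
$$\frac4{D_4}-\frac s{D_s}=\frac{\delta^2(1-\lambda)^2}{D_4D_s}\ge0 .$$
For $\lambda<-1+\delta$ we have $D_s\le2\delta^2$ and $B\le1/D_4$, so this expression is at least $B/2$. The region therefore contributes at most $2(4H_q[4]-sH_q[s])$. This vanishes in the stated limit, because $H$ is continuous at $(k,q)=(\pi,0)$.

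*Near $\lambda=1$.* Put $s=\delta^2$ and $s_0=(1-r)^2/r\sim|q|^2$, and take $q$ so small that $s_0<s$. Note that $(1-\lambda)^2-\lambda s_0=-(\lambda-r)(1-r\lambda)/r$. Partial fractions in the variable $(1-\lambda)^2/\lambda$ give
$$\frac{s(\lambda-r)^2(1-r\lambda)^2}{r^2D_0D_{s_0}D_s}=\frac{s_0}{D_0}-\frac{4s_0s}{(s-s_0)D_{s_0}}+\frac{(s+s_0)^2}{(s-s_0)D_s}. \tag{9}$$
The left side is nonnegative on $(-1,1)$. For $\lambda>1-\delta$ we have $D_s\le2s$ and $D_{s_0}\le2(1-r\lambda)^2/r$, so it is at least $B/4$ there.

Integrate (9) against $\tilde\nu_q$. By Proposition 4, $s_0H_q[0]\to\sigma^2$ and $s_0H_q[s_0]\to\sigma^2/2$ as $q\to0$. Thus
$$\limsup_{q\to0}\int_{\lambda>1-\delta}B\,d\tilde\nu_q\le4\big(\sigma^2-2\sigma^2+sH_0[s]\big).$$
This tends to $0$ with $\delta$, again by Proposition 4. So (H2) holds.

**Verification of (H3).** We have
$$\sum_{j=1}^\ell\xi_j(u)=\varphi_\ell(u)-\varphi_0(u)+\sum_{j=0}^{\ell-1}\varphi_j((1-P)u).$$
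Each term of the last sum has variance at most
$$C\iint\frac{|q|^2|\hat u(q)|^2}{k^2+|q|^2}\,dk\,dq\le C\int|q|\,|\hat u(q)|^2\,dq,$$
which tends to $0$ along flat sequences. So, up to an error vanishing in $L^2$, a linear combination of $Y_n$ and $\theta Y_n$ equals $\zeta(u_n)$, where
$$\zeta_y=\alpha(\varphi_{(\ell,y)}-\varphi_{(0,y)})+\alpha'(\varphi_{(-\ell,y)}-\varphi_{(0,y)}).$$

This is a centred stationary field on $\mathbb Z^{d-1}$, and it is reflection positive in the coordinate hyperplanes. By Lemma 1 it is ergodic in each coordinate direction. Its spectral measure is the $q$-marginal of $|c(k)|^2\mu$, where $c(k)=\alpha(e^{i\ell k}-1)+\alpha'(e^{-i\ell k}-1)$.

Because $\ell$ is even, $|c(k)|\le C_\ell|\sin k|\le C_\ell\,\varrho(k,q)$. This removes any atom at $\boldsymbol\pi$, and it makes $|c|^2H$ bounded by Proposition 4. By bounded convergence, $\zeta$ has a continuous spectral density. Proposition 9 now gives (H3).

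**Conclusion.** Given $f_n$ as in the theorem, define real functions $g_n$ by
$$\hat g_n(p)=\frac{\hat f_n(p)\,\mathbf 1_{|p|\le1}}{1-r(q)e^{-ik}}.$$
The hypotheses on $f_n$ imply that $g_n$ is flat and that $Q(g_n)\to\gamma$. Each $g_n$ lies in the closure of the class allowed in Proposition 7. Moreover,
$$\mathbb E\big(\varphi(f_n)-\xi(g_n)\big)^2\le C\sup_{|p|>1}|\hat f_n(p)|^2\to0 .$$
Proposition 7 gives the claimed convergence. The zero-sum condition served only to define $\varphi(f_n)$, so the last sentence of the theorem follows from Section 2. ∎

## 5. Proofs of the applications

### 5.1 Two standard tools

**Tori adapted to a mirror.** Extend a root $v$ to an orthogonal basis $v_1,\dots,v_d$ of roots. Consider the torus
$$\mathsf T_n^v=\mathbb Z^d/\langle2nv_1,\dots,2nv_d\rangle .$$
The quantity $x\cdot v_i$ is defined modulo $2n|v_i|^2$ and changes by at most $1$ along an edge. The reflection $\theta_{v_i}$ fixes every site where this quantity equals $0$ or $n|v_i|^2$. These sites separate two halves that are exchanged by the reflection.

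In a nearest-neighbour model, conditionally on the values at the fixed sites, the two halves are independent with mirror-image laws. So the torus measure is reflection positive for each $v_i$.

Different mirrors need different tori. A state is FRP if it is a local limit of measures on $\mathsf T_n^v$ for every root $v$.

**A Mermin–Wagner lower bound.** Let $\varphi$ be scalar and FRP. Suppose that for each finitely supported $g$ there is a variable $Z_g$ such that, for all zero-sum $f$,
$$\mathbb E[Z_g\varphi(f)]=c\,(f,g),\qquad\mathbb EZ_g^2\le\kappa\|\nabla g\|^2 .$$
Taking $f=-\Delta g$ and using the Cauchy–Schwarz inequality gives $c^2\|\nabla g\|^2\le\kappa\,\mathbb E\varphi(\Delta g)^2$. Let $g=\psi(\cdot/L)$ with $0\neq\psi\in C_c^\infty(\mathbb R^d)$, and let $L\to\infty$. Theorem A(a) gives
$$\sigma^2\ge c^2/\kappa. \tag{10}$$

### 5.2 Proof of Theorem B

**Part 1.** Normalise $V(0)=0$, and consider the model on $\mathsf T=\mathsf T_n^v$ with $\varphi_0=0$. Nearly constant configurations show that its partition function satisfies $Z(V)\ge c^{|\mathsf T|}$. Keeping only the edges of a spanning tree gives $Z(V/2)\le C^{|\mathsf T|}$. By Jensen's inequality and translation invariance, $\mathbb E\,V(\varphi_x-\varphi_y)\le C$ on each edge. Hence $\mathbb E|\varphi_x-\varphi_y|\le C$.

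The law of an increment is log-concave. This follows from Prékopa's theorem for $E=\mathbb R$ and from [Sh, Lemma 8.2.4] for $E=\mathbb Z$. So all its moments are bounded uniformly in $n$.

For $E=\mathbb R$ we also need an entropy bound. The torus density is at most $c^{-|\mathsf T|}$, so its entropy is at least $-C|\mathsf T|$. Each single increment has entropy at most $C$. Pack the torus with translates of a fixed box $\Lambda$, and extend spanning trees of these boxes to a spanning tree of the torus. By subadditivity, for large $n$ the increments in $\Lambda$ have entropy at least $-C|\Lambda|$. Together with the moment bound, this makes their densities uniformly integrable.

In both cases a subsequence converges on all bounded local functions. The limit is a translation-invariant gradient Gibbs measure with finite moments and finite specific free energy. It is reflection positive for $v_1,\dots,v_d$, so by Lemma 1 almost all its ergodic components have slope zero. By Sheffield's uniqueness theorem, the limit is $\mathbb P_V$. Since $v$ was arbitrary, $\mathbb P_V$ is FRP and Theorem A applies.

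**Part 2.** Let $\Lambda_R=[-R,R]^2$. We use three known results for super-Gaussian potentials.

* If the model is delocalised, then $\operatorname{Var}_{\Lambda_R}(\varphi_0)\ge c\log R$ for large $R$, with zero boundary values [La].
* On any finite connected graph with zero boundary values, $|\varphi|$ satisfies the FKG inequality [LO, Theorem 2.8].
* If the model is not delocalised, the heights themselves have an ergodic Gibbs measure, and its moments are finite [LO, Theorem 2.7 and Section 3].

On a large torus with $\varphi_0=0$, take $R=|x|_\infty-1$. Condition on the event that $\varphi$ vanishes outside $x+\Lambda_R$, which is decreasing in $|\varphi|$. By FKG, $|\varphi_x-\varphi_0|$ stochastically dominates the absolute height at the centre of $\Lambda_R$. This domination passes to $\mathbb P_V$. In the delocalised case, (1) then gives $\sigma_V^2\ge\pi c$.

Otherwise, the gradient of the Gibbs measure in the third item has slope zero. It has finite specific free energy, because $V$ grows at most quadratically. So it equals $\mathbb P_V$. Then $\operatorname{Var}(\varphi_x-\varphi_0)$ is bounded, and (1) gives $\sigma_V=0$.

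**Part 3.** Let $\mathcal H$ be the formal Hamiltonian, $\partial_g=\sum_xg(x)\,\partial/\partial\varphi_x$ and $Z_g=\partial_g\mathcal H$. Integration by parts in the Gibbs conditional laws gives $\mathbb E[Z_gF]=\mathbb E[\partial_gF]$. For $F=\varphi(f)$ and $F=Z_g$ this is justified by the moment bounds. So (10) applies with $c=1$ and $\kappa=\mathbb E\,V''(\varphi_{e_1}-\varphi_0)$. ∎

### 5.3 Proof of Theorem C

We use the Lee–Yang theorem for $N=2,3$. On a finite graph, the partition function with complex fields $\mathbf h_x\in\mathbb C^N$ is nonzero under either of the following conditions.

* **(LY1)** $\operatorname{Re}h_x^1>\sum_{a\ge2}|h_x^a|$ for all $x$. See [FR, Theorem 4 and Proposition 6].
* **(LY2)** $\operatorname{Re}h_x^1>0$ for all $x$, and the other components are real constants. For $N=2$ see [LS]. For $N=3$ this is the theorem of [SF], passed to the classical limit as in [FR, Proposition 6].

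By symmetry, any coordinate may play the role of the first.

**Step 1: $\mathbb P_h$ does not depend on the shape of the tori.** We follow the argument of [FR]. On a torus $\mathsf T$, take the fields
$$\mathbf h_x=he_1+\sum_{j=1}^n\varepsilon_je^{ip_j\cdot x}e_{a_j},$$
with $p_j$ in the dual torus. By (LY1), $|\mathsf T|^{-1}\log Z$ is analytic on $\{\operatorname{Re}h>\sum|\varepsilon_j|\}$. Its real part is locally bounded above, and its value at $h=1$, $\varepsilon=0$ is bounded. Hence it is locally bounded, uniformly in $\mathsf T$ and the $p_j$.

Cauchy's estimate, translation invariance and Fourier inversion now bound each cumulant $\langle S_{x_1}^{a_1};\dots;S_{x_n}^{a_n}\rangle$. The bound is uniform in $\mathsf T$ and locally uniform on $\{\operatorname{Re}h>0\}$. For large real $h$, Dobrushin's uniqueness condition holds, so these cumulants have the same limit along all the families $\mathsf T_n^v$. By Vitali's theorem the same is true for every $h>0$.

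Thus $\mathbb P_h$ is well defined and FRP. Consequently $\mathbb P^+$ is an FRP Gibbs state at $h=0$, and it is invariant under orthogonal maps of the transverse components.

**Step 2: the two-point function.** The number $m$ is the right derivative of the pressure at $h=0$. By rotation invariance, every translation-invariant Gibbs state therefore has $|\mathbb ES_0|\le m$. So almost every ergodic component of $\mathbb P^+$ has mean spin $me_1$. In particular, the transverse fields have no spectral atom at $0$.

Let $A$ be the constant of Theorem A(a) for $S^2$. The infrared bound [FSS] holds on cubic tori for all $h$. In the limit it gives
$$\mu(dp)\le\frac{dp}{\beta\sum_i(2-2\cos p_i)}.$$
Hence $A\le1/\beta$, and Proposition 5 gives $\mathbb E^+[S_0^aS_x^a]=(A+o(1))G(x)$ for $a\ge2$.

For the lower bound, let $\partial_g$ generate the rotation of each $S_x$ in the $(1,2)$-plane at speed $g(x)$. Put $Z_g=\partial_g\mathcal H$, where $\mathcal H=-\beta\sum S_x\cdot S_y$. Integration by parts gives
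$$\mathbb E^+[Z_gS^2(f)]=m(f,g),\qquad\mathbb E^+Z_g^2=\mathbb E^+\partial_g^2\mathcal H\le\beta\|\nabla g\|^2 .$$
So (10) gives $A\ge m^2/\beta$.

**Step 3: the Gaussian limit.** By Lemma 1 and Theorem A, in almost every ergodic component $\omega$ the transverse field has a Gaussian limit with covariance $\Sigma_\omega\otimes(-\Delta)^{-1}$. It remains to show that $\Sigma_\omega=A\,I$ almost surely.

Fix a transverse unit vector $a$ and put $\sigma_\omega^2=a\cdot\Sigma_\omega a$. The spectral density of $a\cdot S$ is the average of those of the components. This holds at every point of $\Omega$, because the constant in (4) is uniform. The monotone limit in Proposition 4 then gives $\mathbb E\,\sigma_\omega^2=A$.

Take a nonzero $f\ge0$ in $C_c^\infty(\mathbb R^d)$. Put $X_L=(a\cdot S)(f_L)$ and $\gamma=(f,(-\Delta)^{-1}f)$. On a torus with field $he_1$, the function $z\mapsto\mathbb Ee^{zX_L}$ is even and of exponential type. By (LY2) and Hurwitz's theorem, its zeros are purely imaginary. Its Hadamard product gives Newman's inequality [Ne],
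$$\mathbb Ee^{X_L}\le\exp(\tfrac12\mathbb EX_L^2).$$
This passes to $\mathbb P^+$. Letting $L\to\infty$ and using Fatou's lemma,
$$\mathbb E\,e^{\gamma\sigma_\omega^2/2}\le e^{\gamma A/2}.$$
Since $\mathbb E\,\sigma_\omega^2=A$, strict convexity of the exponential forces $\sigma_\omega^2=A$ almost surely. Applying this to countably many $a$ gives $\Sigma_\omega=A\,I$. ∎

### 5.4 Proof of Theorem D

At the critical point the Gibbs state is unique [ADS]. It is therefore centred, ergodic and the limit of all torus measures, so it is FRP. The infrared bound [FSS] allows us to apply Proposition 5, which gives the two-point function as $(\sigma^2+o(1))G(x)$. For $d\ge5$, Duminil-Copin and Panis [DP] proved the lower bound $c|x|^{2-d}$. Hence $\sigma>0$, and Theorem A(b) gives the scaling limit. ∎
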